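\documentclass[leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{mathptmx,amsmath,amssymb,amsthm,geometry,enumitem,hyperref}
\setlist{nolistsep}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{es}[equation]{Example}
\newtheorem{rem}[equation]{Remark}
\newtheorem{nota}[equation]{Notation}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\der}{\operatorname{D}^{\mathrm{b}}}
\newcommand{\md}{\operatorname{mod-}}
\newcommand{\usd}{\operatorname{\overline{Sdim}}}
\newcommand{\lsd}{\operatorname{\underline{Sdim}}}
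\newcommand{\ud}{\overline{d}}
\newcommand{\ld}{\underline{d}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Ddim}{Ddim}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\sk}{sk}

\begin{document}
\begin{center}
{\LARGE\textbf{Serre dimensions in a semiorthogonal decomposition}}
\par\vspace{1ex}
Claude. Autonomous unpublished manuscript
\end{center}
\tableofcontents
\par\vspace{4ex}
\noindent{\large\textbf{Abstract}}\hspace{2ex}
For smooth and proper dg categories in characteristic zero, we prove that the lower Serre dimension of a semiorthogonal component is at most the upper Serre dimension of the whole category, and that the upper Serre dimension is never negative. Over an algebraically closed field, we show that it is less than one exactly for the derived categories of Dynkin quivers. We also bound the lower Serre dimension by the diagonal dimension.
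\par\vspace{2ex}
\noindent{\large\textbf{Keywords}}\hspace{2ex}
semiorthogonal decomposition; Serre dimension; fractional Calabi--Yau categories; Dynkin quivers; topological Hochschild homology.

\phantomsection
\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

A component of a semiorthogonal decomposition should not have larger dimension than the category containing it. When the components carry compatible bounded t-structures, Lorenzin's formula for the homological dimension of the glued heart \cite[Theorem 2.7]{lor} gives a statement of this kind. In dimension one, his formula leads to an identification of the category with the derived category of a quiver.

In general no hearts are given, and one needs an intrinsic notion of dimension. For a smooth and proper dg category $\T$, the Serre functor $S$ provides two. The \emph{lower} and \emph{upper Serre dimensions} $\lsd\T\le\usd\T$ of Elagin and Lunts \cite{el} are the speeds at which the powers of $S$ move the two ends of a generator. Both equal $\dim X$ for $\T=\der(X)$, and both equal $a/b$ if $\T$ is fractional Calabi--Yau with $S^b\cong[a]$. Two known results are the models for this paper.

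\par\vspace{1ex}\noindent
\textbf{Theorem -- Kuznetsov.} \cite[Section 5]{kuz} \textit{Let $X$ be a smooth projective variety. If a nonzero admissible subcategory of $\der(X)$ has Serre functor $[n]$, then $n\le\dim X$.}

\par\vspace{1ex}\noindent
\textbf{Theorem -- Kikuta--Ouchi--Takahashi.} \cite{kot} \textit{A connected smooth and proper dg category over $\mathbb{C}$ which has a stability condition of global dimension less than $1$ is the derived category of a Dynkin quiver.}

\par\vspace{1ex}\noindent
The first theorem is read off from Hochschild homology, which does not see fractional dimensions. The second one starts from a stability condition, and so from a heart. Can such results be obtained from the Serre functor alone?

Neither of the two Serre dimensions is monotone in semiorthogonal decompositions, and the lower one can be negative \cite{el,elagin}. Elagin and Lunts posed the problem of finding a monotone replacement. They conjectured that $\usd\T\ge0$ \cite[Conjecture 1.2]{el}, with equality expected only in trivial cases \cite[Introduction]{elagin}. They also conjectured that, when the two Serre dimensions agree, they are bounded by the diagonal dimension $\Ddim\T$; this is the second inequality of \cite[Conjecture 1.1]{el}. We settle these questions over a field $\K$ of characteristic zero. All categories below are nonzero, smooth and proper.

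\par\vspace{1ex}\noindent
\textbf{\ref{thm:mono}. Theorem.} If there is a separable functor $\U\to\T$, then $\lsd\U\le\usd\T$. In particular, this holds for every semiorthogonal component $\U$ of $\T$, and $\usd\T\ge0$.

\par\vspace{1ex}\noindent
Thus the dimension of a fractional Calabi--Yau component of $\der(X)$ lies between $0$ and $\dim X$, and no smooth and proper category is Calabi--Yau of negative dimension. It also follows that there is a monotone and additive dimension function between the two Serre dimensions (Corollary \ref{cor:delta}). The same method shows that $\HH_i(\T)=0$ for $|i|>\usd\T$ (Theorem \ref{thm:hoch}); these two invariants were compared for residual categories of complete intersections in \cite[Remark 1.8]{kp}. A graded variant of the method gives the following.

\par\vspace{1ex}\noindent
\textbf{\ref{thm:ddim}. Theorem.} $\lsd\T\le\Ddim\T$.

\par\vspace{1ex}\noindent
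Separable functors are much more common than fully faithful ones, and we construct them from the Auslander--Reiten quiver. This leads to a classification in which no t-structure, stability condition or exceptional object is assumed.

\par\vspace{1ex}\noindent
\textbf{\ref{thm:ade}. Theorem.} Let $\K$ be algebraically closed. Then $\usd\T<1$ if and only if $\T\cong\der(\md\K Q)$, where $Q$ is a finite disjoint union of Dynkin quivers of types $A$, $D$, $E$.

\par\vspace{1ex}\noindent
The proofs use reduction modulo a large prime $p$. A nonzero class in the Hochschild homology of a bimodule $M$ has a nonzero image under the Frobenius map, in the Tate cohomology of the $p$-th cyclic tensor power of $M$. Letting $p$ grow, we get information on the asymptotic behaviour of the powers of $M$. The use of the Frobenius map for smooth and proper categories goes back to Kaledin \cite{kal} and, in topological form, to Mathew \cite{mat}. The version with coefficients is due to Lipshitz--Treumann \cite{lt}, Lawson \cite{law} and Krause--McCandless--Nikolaus \cite{kmn}. Our contribution is its application to dimension theory. We do not treat fields of positive characteristic, nor the other assertions of \cite[Conjectures 1.1 and 1.2]{el}.

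\par\vspace{1ex}\noindent\hrulefill\par\vspace{1ex}\noindent
Section 1 collects elementary estimates on tensor powers of bimodules, and Section 2 discusses the Frobenius map. The comparison of Serre dimensions is proved in Section 3. Section 4 concerns the diagonal dimension, and Section 5 contains the classification. Appendix A explains how to pass from $\K$ to a localization of the sphere spectrum.

\section{Some basic results on Serre dimensions}

This section fixes the notation and shows that a strict bound on a Serre dimension is witnessed by finitely many tensor powers. Throughout the paper, $\K$ is a field of characteristic zero, complexes are graded cohomologically, and tensor products are derived.

\begin{defn}
A dg algebra $A$ over a field is \emph{proper} if its total cohomology is finite-dimensional, and \emph{smooth} if $A$ is perfect over $A^e=A^{\mathrm{op}}\otimes A$. A \emph{smooth and proper category} is a dg category quasi-equivalent to $\Perf(A)$, for a nonzero smooth and proper $A$. Functors between such categories are dg functors, up to quasi-equivalence.
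\end{defn}

Examples are $\der(X)$ for a smooth projective variety $X$, and $\der(\md A)$ for a finite-dimensional $\K$-algebra of finite global dimension. A nonzero semiorthogonal component of a smooth and proper category is smooth and proper \cite{ls}.

\begin{nota}
For a complex $V$, we write $\inf V$ and $\sup V$ for the infimum and the supremum of $\{i\mid H^i(V)\ne0\}$. A \emph{pair} $(A,M)$ consists of a dg algebra and a bimodule. It is \emph{finite} if $A$ is smooth and proper and $M$ is perfect over $A^e$. We set
\[
M^n=M\otimes_A\dots\otimes_AM\quad(n\text{ factors}),\qquad \HH(A,M)=A\otimes_{A^e}M,\qquad \HH_i(A,M)=H^{-i}\HH(A,M).
\]
A \emph{morphism of pairs} $(B,N)\to(A,M)$ consists of a morphism of dg algebras $B\to A$ and a morphism $N\to M$ in the derived category of $B$-bimodules. It induces a map $\HH(B,N)\to\HH(A,M)$.
\end{nota}

\begin{defn}
A \emph{presentation of $A$ of length $r$ and width $c$} expresses the bimodule $A$ as a retract of an iterated extension of $r+1$ bimodules, each a finite direct sum of shifts $(A\otimes A)[i]$ with $|i|\le c$.
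\end{defn}

A dg algebra is smooth if and only if it has a presentation.

\begin{lem}\label{lem:growth}
Let $(A,M)$ be a finite pair over any field, and let $A$ have a presentation of width $c$. Then the limits
\[
\ud(M)=\lim_{n\to\infty}\frac{-\inf M^n}{n},\qquad \ld(M)=\lim_{n\to\infty}\frac{-\sup M^n}{n}
\]
exist in $[-\infty,+\infty]$. Moreover, the following hold for real numbers $a$ and $b$.
\begin{enumerate}
\item If $\ud(M)<a$, then $\inf M^n\ge c-an$ for all large $n$. If this inequality holds for one $n$, then $\inf\HH(A,M^\ell)\ge-a\ell-C$ for all $\ell\ge1$.
\item If $\ld(M)>b$, then $\sup M^n\le-c-bn$ for all large $n$. If this inequality holds for one $n$, then $\sup\HH(A,M^\ell)\le-b\ell+C$ for all $\ell\ge1$.
\end{enumerate}
The constant $C$ depends only on $a$ or $b$, on $c$ and $n$, and on the degrees in which $M,\dots,M^n$ have cohomology.
\end{lem}
\begin{proof}
For bimodules $X$ and $Y$, the complex $X\otimes_AY=X\otimes_AA\otimes_AY$ is a retract of an iterated extension of complexes $(X\otimes Y)[i]$ with $|i|\le c$. The complex $\HH(A,X)$ is built in the same way from the $X[i]$. Hence
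\[
\inf(X\otimes_AY)\ge\inf X+\inf Y-c,\qquad \inf\HH(A,X)\ge\inf X-c.
\]
The sequence $c-\inf M^n$ is therefore subadditive, so $\ud(M)$ exists. The first assertion of item 1 is then clear. For the second one, write $\ell=qn+j$ with $1\le j\le n$. Then
\[
\inf\HH(A,M^\ell)\ge\inf M^j+q(\inf M^n-c)-c\ge-a\ell+(\inf M^j+aj-c).
\]
The statements about $\sup$ are proved in the same way.
\end{proof}

\begin{defn}\cite[Section 5]{el}.
The Serre functor $S$ of a smooth and proper category $\T=\Perf(A)$ is the tensor product with the linear dual $A^*$. The \emph{upper} and \emph{lower Serre dimensions} of $\T$ are
\[
\usd\T=\ud(A^*),\qquad\lsd\T=\ld(A^*).
\]
\end{defn}

Since $(A^*)^n=\RHom(A,S^nA)$, these numbers can be computed with any generator of $\T$ in place of $A$. They are finite, and additive under tensor products of categories \cite[Section 5]{el}.

\begin{es}\label{es:dim}
If $X$ is a smooth projective variety, both Serre dimensions of $\der(X)$ equal $\dim X$. If $S^b\cong[a]$ with $b>0$, both equal $a/b$. For a Dynkin quiver with Coxeter number $h$ one has $S^h\cong[h-2]$, so both equal $1-2/h$. In type $A_n$, this is $(n-1)/(n+1)$. See \cite{el,elagin}.
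\end{es}

\begin{rem}\label{rem:inverse}
The inverse of $S$ is given by the bimodule $A^!=\RHom_{A^e}(A,A^e)$ \cite{shk1}. By Serre duality, $\RHom(A,S^{-n}A)$ is dual to $\RHom(A,S^{n+1}A)$. Therefore $\ud(A^!)=-\lsd\T$. Notice also that $\HH_0(A,A^!)=\Hom_{A^e}(A,A)\ne0$.
\end{rem}

\section{The Frobenius map with coefficients}

Here we recall the Frobenius map and show that it detects nonzero rational classes. The map is defined over the sphere spectrum $\Sph$, so we now allow pairs $(R,M)$ in which $R$ is an associative ring spectrum and $M$ is a bimodule. Unadorned tensor products of spectra are taken over $\Sph$. If $\F$ is $\Q$ or $\F_p$, then $(R\otimes\F,M\otimes\F)$ is a pair over $\F$ in the previous sense, with $H^i=\pi_{-i}$.

The topological Hochschild homology $\THH(R,M)$ is the realization of the cyclic bar construction $M\otimes R^{\otimes\bullet}$. It satisfies $\THH(R,M)\otimes\F\simeq\HH(R\otimes\F,M\otimes\F)$. The spectrum $\THH(R,M_1\otimes_R\dots\otimes_RM_p)$ is invariant under cyclic permutations of the bimodules $M_i$, and this gives an action of the cyclic group $C_p$ on $\THH(R,M^p)$. We denote the Tate construction by $(-)^{tC_p}$.

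\begin{thm}\label{thm:kmn}\emph{\cite[Theorem D and Section 6]{kmn}.}
For every prime $p$ there is a map
\[
\varphi_p\colon\THH(R,M)\to\THH(R,M^p)^{tC_p},
\]
natural in the pair $(R,M)$. For $R=\Sph$, it is the Tate diagonal $M\to(M^{\otimes p})^{tC_p}$ of \cite[Section III.1]{ns}.
\end{thm}

\begin{nota}
We set $\Theta_p(R,M)=\THH(R,M^p)\otimes\F_p$. This is the complex $\HH(R\otimes\F_p,(M\otimes\F_p)^p)$, equipped with an action of $C_p$. The map $\varphi_p$ induces a homomorphism
\[
\Phi_p\colon\pi_0\THH(R,M)\to\pi_0\bigl(\Theta_p(R,M)^{tC_p}\bigr),
\]
which is again natural in the pair.
\end{nota}

\begin{defn}
Let $k$ be a commutative ring spectrum. A pair $(R,M)$ is \emph{finite over $k$} if $R$ is a $k$-algebra, perfect as a $k$-module, and both $R$ and $M$ are perfect over $R^{\mathrm{op}}\otimes_kR$. Presentations are defined as before.
\end{defn}

The next statement is a form of the degeneration results of \cite{kal,mat,lt,law}. We include the proof.

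\begin{prop}\label{prop:detect}
Let $(R,M)$ be finite over $\Sph[1/m]$, and let $x\in\pi_0\THH(R,M)$ have infinite order. Then $\Phi_p(x)\ne0$ for all but finitely many primes $p$.
\end{prop}
\begin{proof}
Let $p\nmid m$. Since the Tate construction is lax monoidal, $\varphi_p$ gives a natural map
\begin{equation}\label{eq:cartier}
\THH(R,M)\otimes\F_p^{tC_p}\to\Theta_p(R,M)^{tC_p}.
\end{equation}
We claim that it is an equivalence.

Both sides are exact functors of $M$. For the right-hand side, this is the argument of \cite[Proposition III.1.1]{ns}. A cofibre sequence $M'\to M\to M''$ induces a finite equivariant filtration of $\Theta_p(R,M)$. Its $j$-th graded piece is the sum of the spectra $\THH(R,M_1\otimes_R\dots\otimes_RM_p)\otimes\F_p$ in which $j$ of the $M_i$ equal $M''$ and the others equal $M'$. For $0<j<p$ the group $C_p$ permutes the summands freely, so the Tate construction of this piece vanishes.

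As $M$ is perfect, we may thus assume $M=R\otimes R$. The morphism of pairs $(\Sph,R)\to(R,R\otimes R)$ given by $v\mapsto v\otimes1$ is an equivalence on $\THH$ and on $\Theta_p$: for both pairs, these are $R$ and $R^{\otimes p}\otimes\F_p$. So it suffices to treat pairs $(\Sph,V)$, where $V$ is a perfect $\Sph[1/m]$-module. By exactness we may take $V=\Sph[1/m]$, and since $p\nmid m$ we may replace it by $\Sph$. The Tate diagonal of $\Sph$ is the unit map, so \eqref{eq:cartier} is then the identity of $\F_p^{tC_p}$. This proves the claim.

The spectrum $\THH(R,M)$ is a perfect $\Sph[1/m]$-module. Hence the Hurewicz image of $x$ is an element of infinite order in a finitely generated $\Z[1/m]$-module, and the image of $x$ in $\pi_0(\THH(R,M)\otimes\F_p)$ is nonzero for almost all $p$. The unit $\F_p\to\F_p^{tC_p}$ is split injective, so $x\otimes1$ is nonzero in the source of \eqref{eq:cartier}. Its image is $\Phi_p(x)$.
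\end{proof}

\begin{rem}\label{rem:null}
Let $X$ and $Y$ be complexes over $\F_p$ with an action of $C_p$. If $\sup X<\inf Y$, the space of maps $X\to Y$ is contractible, and so is its space of homotopy fixed points. Every equivariant map $X\to Y$ is therefore equivariantly null, and induces the zero map $X^{tC_p}\to Y^{tC_p}$.
\end{rem}

\section{Semiorthogonal decompositions and separable functors}

We first prove a vanishing theorem for morphisms of pairs. The other results of this section follow by applying it to the Serre bimodule.

\begin{thm}\label{thm:vanish}
Let $(B,N)\to(A,M)$ be a morphism of finite pairs over $\K$. If $\ud(M)<\ld(N)$, then the induced map $\HH_0(B,N)\to\HH_0(A,M)$ is zero.
\end{thm}
\begin{proof}
Choose real numbers with $\ud(M)<a<b<\ld(N)$, and presentations of $A$ and $B$ of a common width $c$. By Lemma \ref{lem:growth}, there is $n$ such that
\begin{equation}\label{eq:witness}
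\inf M^n\ge c-an,\qquad\sup N^n\le-c-bn.
\end{equation}
Suppose the map is nonzero. Proposition \ref{prop:model} gives a morphism $f\colon(\tilde B,\tilde N)\to(\tilde A,\tilde M)$ of finite pairs over some $\Sph[1/m]$, and a class $y\in\pi_0\THH(\tilde B,\tilde N)$ whose image $f(y)$ has infinite order. Moreover, for every $p\nmid m$, the reductions modulo $p$ have presentations of width $c$, and the first $n$ powers of the reduced bimodules have cohomology in the same degrees as over $\K$.

In particular, the reductions satisfy \eqref{eq:witness}. We apply Lemma \ref{lem:growth} over $\F_p$ with $\ell=p$, and get
\[
\sup\Theta_p(\tilde B,\tilde N)\le-bp+C,\qquad\inf\Theta_p(\tilde A,\tilde M)\ge-ap-C,
\]
where $C$ does not depend on $p$. For large $p$, the first bound is smaller than the second. By Remark \ref{rem:null}, $f$ then induces the zero map on $\Theta_p^{tC_p}$, and naturality gives $\Phi_p(f(y))=0$. This contradicts Proposition \ref{prop:detect}.
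\end{proof}

\begin{defn}
Let $F\colon\U\to\T$ be a functor between smooth and proper categories, let $G$ be a generator of $\U$, and put $B=\REnd(G)$. We call $F$ \emph{separable} if the map $B\to\REnd(FG)$ has a left inverse in the derived category of $B$-bimodules.
\end{defn}

If $F^R$ is the right adjoint of $F$, this map is the unit $\mathrm{id}\to F^RF$, seen as a morphism of bimodules. So the notion does not depend on $G$, and it is stable under compositions and tensor products of functors.

\begin{es}\label{es:sep}
Every fully faithful functor is separable. If $X\in\T$ is nonzero, the functor $\Perf(\K)\to\T$ sending $\K$ to $X$ is separable, because $\K\to\REnd(X)$ is injective on cohomology.
\end{es}

\begin{thm}\label{thm:mono}
Let $\U$ and $\T$ be smooth and proper categories over $\K$. If there is a separable functor $F\colon\U\to\T$, then
\[
\lsd\U\le\usd\T.
\]
In particular, this holds for every nonzero semiorthogonal component $\U$ of $\T$, and $\usd\T\ge0$.
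\end{thm}
\begin{proof}
Let $G$ and $G'$ be generators of $\U$ and $\T$, and put $B=\REnd(G)$ and $A=\REnd(FG\oplus G')$. Then $\T\cong\Perf(A)$, and there is a morphism of dg algebras $B'=B\times\K\to A$. Projecting $A$ onto its corner $\REnd(FG)$ and using separability, we get a morphism of $B'$-bimodules $\rho\colon A\to B$ with $\rho(1)=1$ in $H^0(B)$. Its dual defines a morphism of finite pairs $(B',B^*)\to(A,A^*)$.

Evaluation at $1$ gives a linear form on $\HH_0(A,A^*)$. The composition
\[
H^0(B^*)\to\HH_0(B',B^*)\to\HH_0(A,A^*)\to\K
\]
sends $\lambda$ to $\lambda(\rho(1))=\lambda(1)$, so it is nonzero. By Theorem \ref{thm:vanish}, $\ld(B^*)\le\ud(A^*)$. The powers of $B^*$ over $B'$ and over $B$ coincide, so this is the required inequality. The last sentence follows from Example \ref{es:sep}.
\end{proof}

\begin{cor}
Let $X$ be a smooth projective variety over $\K$, and let $\U\subset\der(X)$ be a nonzero admissible subcategory. Then $\lsd\U\le\dim X$. If the Serre functor of $\U$ satisfies $S^b\cong[a]$ with $b>0$, then $0\le a/b\le\dim X$.
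\end{cor}
\begin{proof}
Combine Theorem \ref{thm:mono} with Example \ref{es:dim}.
\end{proof}

In \cite[Theorem 2.7]{lor}, the dimension of a heart is compared with the components from which the heart is glued. We can now drop every relation between the heart and the decomposition. For a heart $\mathcal{A}\subset\T$, let $\dim_\T\mathcal{A}$ be the supremum of the integers $i$ with $\Hom(\mathcal{A},\mathcal{A}[i])\ne0$.

\begin{cor}
Let $\mathcal{A}$ be the heart of any bounded t-structure on a smooth and proper category $\T$. Then $\lsd\U\le\dim_\T\mathcal{A}$ for every nonzero semiorthogonal component $\U$ of $\T$.
\end{cor}
\begin{proof}
We may assume that $h=\dim_\T\mathcal{A}$ is finite. For $X,Y\in\mathcal{A}$ and $i>h$ we have $\Hom(Y[i],SX)=\Hom(X,Y[i])^*=0$. Hence $S\T^{\ge0}\subset\T^{\ge-h}$. For a generator $G$, it follows that $\inf\RHom(G,S^nG)+nh$ is bounded below. So $\usd\T\le h$, and Theorem \ref{thm:mono} applies.
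\end{proof}

\begin{cor}\label{cor:delta}
There is a real-valued function $\delta\ge0$ on smooth and proper categories over $\K$ such that:
\begin{enumerate}
\item $\lsd\T\le\delta(\T)\le\usd\T$;
\item $\delta(\U\otimes\T)=\delta(\U)+\delta(\T)$;
\item $\delta(\U)\le\delta(\T)$ whenever there is a separable functor $\U\to\T$.
\end{enumerate}
\end{cor}
\begin{proof}
We use the sandwich theorem of \cite{fuc}. On a preordered abelian semigroup, if a superadditive function lies below a monotone subadditive one, then there is a monotone additive function between them.

Equivalence classes of smooth and proper categories form an abelian semigroup under $\otimes$. It is preordered by setting $\U\le\T$ when there is a separable functor $\U\to\T$. The function $u(\U)=\inf\{\usd\T\mid\U\le\T\}$ is monotone and subadditive, and $\lsd\le u\le\usd$ by Theorem \ref{thm:mono}. Let $\delta$ be monotone and additive with $\lsd\le\delta\le u$. Finally, $\delta(\T)\ge\delta(\Perf(\K))=0$ by Example \ref{es:sep}.
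\end{proof}

We do not claim that $\delta$ is unique. By item 1, it takes the expected value on varieties and on fractional Calabi--Yau categories.

\begin{thm}\label{thm:hoch}
Let $\T$ be a smooth and proper category over $\K$.
\begin{enumerate}
\item $\HH_i(\T)=0$ for $|i|>\usd\T$.
\item $\HH^{-i}(\T)=0$ for $i>\usd\T-\lsd\T$. In particular, a fractional Calabi--Yau category has no Hochschild cohomology in negative degrees.
\end{enumerate}
\end{thm}
\begin{proof}
Write $\T=\Perf(A)$, and let $N$ be a perfect bimodule. By adjunction, $\Hom_{A^e}(N,A^*)\cong\HH_0(A,N)^*$. The linear form attached to $g\colon N\to A^*$ is $\HH_0(g)$ followed by evaluation at $1$. So, if $\HH_0(A,N)\ne0$, Theorem \ref{thm:vanish} gives $\ld(N)\le\usd\T$.

For $N=A[i]$ we have $\ld(N)=i$ and $\HH_0(A,N)=\HH_{-i}(\T)$. This proves item 1, because $\HH_i(\T)$ is dual to $\HH_{-i}(\T)$ \cite{shk2}. For $N=A^*[i]$ we have $\ld(N)=\lsd\T+i$. As $A^*$ is invertible, $\HH_0(A,N)^*=\Hom_{A^e}(A^*[i],A^*)=\HH^{-i}(\T)$. This proves item 2.
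\end{proof}

\section{Diagonal dimension}

In this section we apply the Frobenius map to a Rees algebra, which is neither smooth nor proper. Its grading by weight takes the place of the estimate on $N$ in Theorem \ref{thm:vanish}.

\begin{defn}\cite[Section 4]{el}.
The \emph{diagonal dimension} $\Ddim\T$ of $\T=\Perf(A)$ is the least $r$ for which there are $X\in\Perf(A^{\mathrm{op}})$ and $Y\in\Perf(A)$ such that the bimodule $A$ is a retract of an iterated extension of $r+1$ finite sums of shifts of $X\otimes Y$.
\end{defn}

This number depends only on $\T$, and it is subadditive under tensor products \cite[Section 4]{el}. After replacing $A$ by $\REnd(A\oplus X^\vee\oplus Y)$, we may assume that $X$ and $Y$ are summands of free modules of rank one. Then $A$ has a presentation of length $r$.

\begin{lem}\label{lem:ghost}
Let $(A,M)$ be a pair over a field, and suppose $A$ has a presentation of length $r$. Let $V_\bullet=M\otimes A^{\otimes\bullet}$ be the cyclic bar construction, and let $\tau^{\le r}V_\bullet$ be its termwise truncation. Then $H^0|\tau^{\le r}V_\bullet|\to\HH_0(A,M)$ is surjective.
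\end{lem}
\begin{proof}
Let $\sk_j$ be the $j$-skeleton of the bar resolution of $A$, and let $K_j$ be the cone of $\sk_j\to A$, with $K_{-1}=A$. The extra degeneracy shows that each $K_{j-1}\to K_j$ is zero on cohomology. A composition of $r+1$ such maps kills every morphism from an iterated extension of $r+1$ sums of shifts of $A\otimes A$, by induction on $r$. Hence $A\to K_r$ is zero, so $\sk_r\to A$ has a section. Tensoring with $M$ over $A^e$, we see that $H^0(\sk_r|V_\bullet|)\to\HH_0(A,M)$ is surjective.

The complex $\sk_r|\tau^{>r}V_\bullet|$ is an iterated extension of summands of $(\tau^{>r}V_j)[j]$ with $j\le r$, so it lies in positive degrees. Therefore $H^0(\sk_r|\tau^{\le r}V_\bullet|)\to H^0(\sk_r|V_\bullet|)$ is surjective as well.
\end{proof}

\begin{thm}\label{thm:ddim}
Every smooth and proper category $\T$ over $\K$ satisfies $\lsd\T\le\Ddim\T$.
\end{thm}
\begin{proof}
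It is enough to prove that $\lsd\T\le\Ddim\T+1$ for all $\T$. Indeed, applying this to $\T^{\otimes n}$ gives $n\lsd\T\le n\Ddim\T+1$ for all $n$.

Write $\T=\Perf(A)$, where $A$ has a presentation of length $r=\Ddim\T$, and put $s=r+1$. Suppose $\lsd\T>s$. By Remark \ref{rem:inverse}, $\ud(A^!)<-s$ and $\HH_0(A,A^!)\ne0$. We apply Proposition \ref{prop:model} to the identity of $(A,A^!)$, and use Lemma \ref{lem:growth} as in the proof of Theorem \ref{thm:vanish}. This gives a finite pair $(R,M)$ over some $\Sph[1/m]$ and a class $x\in\pi_0\THH(R,M)$ of infinite order, such that $R$ has a presentation of length $r$ and
\begin{equation}\label{eq:high}
\inf\Theta_p(R,M)>ps\qquad\text{for all large }p.
\end{equation}

Let $R[t^{\pm1}]=R\otimes\Sph[\Z]$ and $M[t^{\pm1}]=M\otimes\Sph[\Z]$, where $t$ has degree $0$ and weight $1$. The connective covers of a spectrum form a multiplicative filtration, so we have a graded pair
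\[
R^+=\bigoplus_{j\in\Z}(\tau_{\ge-j}R)\,t^j,\qquad M^+=\bigoplus_{j\in\Z}(\tau_{\ge-j}M)\,t^j.
\]
Consider the morphisms of pairs
\[
(R^+,M^+)\xrightarrow{\ \kappa\ }(R[t^{\pm1}],M[t^{\pm1}]),\qquad
(R,M)\xrightarrow{\ \iota\ }(R[t^{\pm1}],M[t^{\pm1}])\xrightarrow{\ \varepsilon\ }(R,M).
\]
Here $\kappa$ is the natural map, $\iota$ places $R$ in weight $0$ and $M$ in weight $s$, and $\varepsilon$ sets $t=1$.

We claim that $\iota(x)$ lies in the image of $\kappa$ after tensoring with $\Q$. Let $U_\bullet\to W_\bullet$ be the weight $s$ part of the map induced by $\kappa$ on rational cyclic bar constructions. Let $H$ and $L$ be the cohomologies of $R\otimes\Q$ and $M\otimes\Q$, and give weight $e$ to their parts of degree $e$. On rational cohomology, $\kappa$ is the inclusion
\[
(H\otimes\Q[t],\,L\otimes\Q[t])\subset(H\otimes\Q[t^{\pm1}],\,L\otimes\Q[t^{\pm1}]).
\]
By the K\"unneth formula, the simplicial map $H^e(U_\bullet)\to H^e(W_\bullet)$ induces on homology the map
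\[
E^e_\bullet\otimes\HH_\bullet(\Q[t])_{s-e}\to E^e_\bullet\otimes\HH_\bullet(\Q[t^{\pm1}])_{s-e}.
\]
Here $E^e_\bullet$ is the Hochschild homology of $(H,L)$ in internal degree $e$, and the subscript $s-e$ is the weight. In weight $w\ge1$, the Hochschild homologies of $\Q[t]$ and $\Q[t^{\pm1}]$ both have basis $t^w$, $t^{w-1}dt$. So the map is bijective for $e\le r$. By the spectral sequence of the skeletal filtration, $|\tau^{\le r}U_\bullet|\to|\tau^{\le r}W_\bullet|$ is an equivalence. Lemma \ref{lem:ghost}, applied to $x$, shows that $\iota(x)$ comes from $|\tau^{\le r}W_\bullet|$, and the claim follows. After replacing $x$ by a nonzero multiple, we have $\iota(x)=\kappa(y)$ for some $y\in\pi_0\THH(R^+,M^+)$.

For a graded pair, $\Theta_p$ is the equivariant direct sum of its weight components. Let
\[
\sigma\colon\Theta_p(R[t^{\pm1}],M[t^{\pm1}])\to\Theta_p(R,M)
\]
be the projection onto weight $ps$ followed by $\Theta_p(\varepsilon)$. Since $\Theta_p(\iota)$ lands in weight $ps$, we have $\sigma\Theta_p(\iota)\simeq\mathrm{id}$. On the other hand, $\sigma\Theta_p(\kappa)$ factors through the weight $ps$ part of $\Theta_p(R^+,M^+)$. This part is a colimit of tensor products of $\F_p$ with spectra $\tau_{\ge-j_i}R$ and $\tau_{\ge-j_i}M$, where $\sum j_i=ps$. So it lies in cohomological degrees at most $ps$. By \eqref{eq:high} and Remark \ref{rem:null}, $\sigma\Theta_p(\kappa)$ is equivariantly null for large $p$. By naturality,
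\[
\Phi_p(x)=\sigma^{tC_p}\Phi_p(\iota(x))=\sigma^{tC_p}\Phi_p(\kappa(y))=(\sigma\Theta_p(\kappa))^{tC_p}\Phi_p(y)=0.
\]
This contradicts Proposition \ref{prop:detect}.
\end{proof}

\section{Categories of Serre dimension less than one}

From now on, $\K$ is algebraically closed and $\T$ is a smooth and proper category. If $\usd\T<1$, classical arguments leave two possible shapes for a component of the Auslander--Reiten quiver. One of them gives a Dynkin quiver, and the other is excluded by Theorem \ref{thm:mono}.

The category $\T$ is Krull--Schmidt, and it has Auslander--Reiten triangles
\[
\tau X\to W\to X\to SX,\qquad\tau=S[-1],
\]
by \cite[Theorem I.2.4]{rvdb}. We call them \emph{AR triangles}, and refer to \cite[Chapter I]{hap} for their basic properties. The multiplicity of an indecomposable $Y$ in $W$ is the dimension of $(\rad/\rad^2)(Y,X)$, and also that of $(\rad/\rad^2)(\tau X,Y)$.

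The first lemma follows the method of Riedtmann \cite{rie}, Happel--Preiser--Ringel \cite{hpr} and Webb \cite{webb}.

\begin{lem}\label{lem:shape}
If $\usd\T<1$, every component $\Gamma$ of the AR quiver of $\T$ is isomorphic to $\Z\Delta$, without multiple arrows, where $\Delta$ is either a Dynkin diagram of type $A$, $D$, $E$ or the half-line $A_\infty$.
\end{lem}
\begin{proof}
Choose $a$ with $\usd\T<a<1$. For $X,Y\in\T$ and large $n$ we have $\inf\RHom(X,S^nY)\ge-an$, so $\Hom(X,\tau^nY)=0$. By Serre duality, $\Hom(X,\tau^{-n}Y)=\Hom(Y,\tau^{n+1}X[1])^*$ also vanishes for large $n$. In particular, no indecomposable is $\tau$-periodic. For a vertex $X_0$ of $\Gamma$, the function
\[
d(X)=\sum_{n\in\Z}\dim\Hom(X_0,\tau^nX)
\]
is finite and $\tau$-invariant. For an AR triangle as above, $d(W)\le2d(X)$. The inequality is strict for $X=X_0$, because the identity of $X_0$ does not lift to $W$. If $d$ vanishes at a vertex, it vanishes at all its neighbours. As $d(X_0)>0$, the function $d$ is positive on $\Gamma$.

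There is no loop at $X_0$. Otherwise $X_0$ would be a summand of the middle term $W$ of the AR triangle ending at $X_0$. There would then be an irreducible map $\tau X_0\to X_0$, so $\tau X_0\not\cong X_0$ would be a summand of $W$ too, giving $d(W)\ge2d(X_0)$. Since $X_0$ is arbitrary, $\Gamma$ has no loops.

By Riedtmann's structure theorem \cite[Theorem 4.15.6]{ben}, $\Gamma\cong\Z\Delta/G$, where $\Delta$ is a valued tree and $G$ is an admissible group of automorphisms; in particular, $G$ acts freely on the vertices. The function $d$ gives a positive subadditive function on $\Delta$ which is not additive. A connected valued graph with such a function is a finite Dynkin diagram or $A_\infty$ (\cite{hpr}; see \cite[Theorem 4.5.8]{ben}). The valuations are symmetric because $\K$ is algebraically closed, so $\Delta$ is simply laced.

Let $g\in G$. As $\Delta$ has finitely many automorphisms, some positive power of $g$ is a power of $\tau$. Since $\Gamma$ has no periodic vertices, $g$ has finite order. There is an integer grading of the vertices of $\Z\Delta$ which increases by one along every arrow, and $g$ must preserve it. So $g$ preserves the two colour classes of the tree $\Delta$, and therefore fixes a vertex of $\Delta$. It then fixes a vertex of $\Z\Delta$, and $g=1$.
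\end{proof}

\begin{rem}[Knitting]\label{rem:knit}
A path algebra is free on its arrows. So any diagram in $\T$ indexed by a finite acyclic quiver defines a functor $F\colon\der(\md B)\to\T$, where $B$ is the path algebra, which sends the indecomposable projectives and the arrows between them to the given diagram.

Suppose $X\to\bigoplus Y_j\to\tau^{-1}X$ is an AR triangle in $\der(\md B)$, and $FX$ lies in a component without multiple arrows. Suppose also that the $FY_j$ are the successors of $FX$, each occurring once, and that the maps $FX\to FY_j$ are irreducible. Then $FX\to\bigoplus FY_j$ is minimal left almost split, so the image of the triangle is an AR triangle. In particular, $F\tau^{-1}X\cong\tau^{-1}FX$, and the maps $FY_j\to F\tau^{-1}X$ are irreducible. This allows us to repeat the argument at the next vertices.
\end{rem}

\begin{prop}\label{prop:ainfty}
If the AR quiver of $\T$ has a component $\Z A_\infty$, then for every $n$ there is a separable functor $\der(\md\K A_n)\to\T$.
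\end{prop}
\begin{proof}
Label the vertices of $\Z A_\infty$ by the pairs of integers $[i,j]$ with $i\le j$. The arrows are $[i,j]\to[i,j+1]$ and, for $i<j$, $[i,j]\to[i+1,j]$. The translation is $\tau[i,j]=[i-1,j-1]$. Let $B=\K A_n$, with the linear orientation. The AR quiver of $\md B$ is the part with $1\le i\le j\le n$, and the projectives are the $[1,j]$.

Choose irreducible maps $[1,1]\to\dots\to[1,n]$ in $\T$, and let $F$ be the resulting functor. For $j<n$, the module $[i,j]$ has the same successors in the two quivers. By Remark \ref{rem:knit} and induction on $i+j$, the functor $F$ preserves the labels of modules, and sends the AR sequences of $\md B$ to AR triangles.

Let $\overline\Hom$ and $\overline\rad$ denote the quotients of $\Hom_\T$ and $\rad$ by the ideal $\rad^\infty=\bigcap_\ell\rad^\ell$. As in the theory of coverings \cite{rie,bg}, we claim that
\begin{equation}\label{eq:cover}
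\Hom_B(X,Y)\to\overline\Hom(FX,FY)\quad\text{is bijective for all }X,Y\in\md B.
\end{equation}
Let $Z\in\T$ be indecomposable, and let $\tau V\to W\xrightarrow{g}V$ be an AR triangle in $\T$. Then $\rad^{\ell+1}(Z,V)=g\circ\rad^\ell(Z,W)$ for all $\ell\ge0$. By induction on $\ell$, if $\rad^\ell(Z,V)\ne\rad^{\ell+1}(Z,V)$ there is a path of length $\ell$ from $Z$ to $V$. So $\overline\Hom(Z,V)=0$ when there is no path. As Hom spaces are finite-dimensional, we also have $\rad^\infty(Z,V)=g\circ\rad^\infty(Z,W)$. Therefore the sequence
\begin{equation}\label{eq:mesh}
\overline\Hom(Z,\tau V)\to\overline\Hom(Z,W)\to\overline\rad(Z,V)\to0
\end{equation}
is exact.

We prove \eqref{eq:cover} for indecomposable $X$ and $Y=[i,j]$, by induction on $i+j$. Modulo the radicals, both sides are $\K$ if $X=Y$ and zero otherwise, so it suffices to compare the radicals. If $i>1$, the AR sequence ending at $Y$ presents $\rad(X,Y)$ as a cokernel in the same way as \eqref{eq:mesh}, and the induction hypothesis applies. If $i=1$, then $\rad(X,Y)=\Hom_B(X,[1,j-1])$, where $[1,0]=0$. There are no paths from $FX$ to $[0,j]$ or to $[0,j-1]$, so \eqref{eq:mesh} gives $\overline\rad(FX,FY)=\overline\Hom(FX,[1,j-1])$. The induction hypothesis applies again, and \eqref{eq:cover} is proved.

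It remains to pass to the derived category of bimodules. Put $E=\REnd(FB)$ and $L=B^*\otimes_BE=\RHom(FB,F(B^*))$. The map $B\to E$ induces a map $B^*\to L$. On $H^0$, this is the map
\[
B^*=\Hom_B(B,B^*)\to\Hom_\T(FB,F(B^*))=H^0(L)
\]
given by $F$. By \eqref{eq:cover}, it is a split monomorphism of ordinary $B$-bimodules. Since $B$ has a projective bimodule resolution of length at most one, the natural map $\HH_0(B,H^0(L))\to\HH_0(B,L)$ is injective. Hence $\HH_0(B,B^*)\to\HH_0(B,L)$ is injective.

For any bimodule $N$, the dual of $\HH_0(B,B^*\otimes_BN)=H^0(N\otimes_{B^e}B^*)$ is $\Hom_{B^e}(N,B)$. So the map $\Hom_{B^e}(E,B)\to\Hom_{B^e}(B,B)$ is surjective. A preimage of the identity is the required left inverse.
\end{proof}

\begin{lem}\label{lem:block}
Suppose the AR quiver of $\T$ has a component $\Gamma\cong\Z\Delta$, with $\Delta$ of type $A$, $D$ or $E$. Then $\Gamma$ is contained in a direct factor of $\T$ equivalent to $\der(\md B)$, where $B$ is the path algebra of an orientation of $\Delta$.
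\end{lem}
\begin{proof}
Choose a section of $\Gamma$, with vertices $E_i$, and irreducible maps along its arrows. We obtain a functor $F\colon\der(\md B)\to\T$ sending the projective $P_i$ to $E_i$. The AR quiver of $\der(\md B)$ is $\Z\Delta$, and the radical of this category is nilpotent \cite[Section I.5]{hap}.

By Remark \ref{rem:knit}, for all $n\ge0$ the functor $F$ sends the AR triangle starting at $\tau^{-n}P_i$ to the one starting at $\tau^{-n}E_i$. All sufficiently large shifts of a given indecomposable are of the form $\tau^{-n}P_i$ with $n\ge0$. So $F$ preserves all AR triangles, and it is injective on isomorphism classes of indecomposables.

Let $u\colon FX\to Y$ be a morphism, with $X$ and $Y$ indecomposable. If $u$ is not invertible, it factors through the image under $F$ of the left almost split map starting at $X$. If $Y$ is not in the essential image of $F$, we can iterate this indefinitely, and nilpotence of the radical gives $u=0$. If $Y=FX'$, we iterate in the same way, subtracting a scalar multiple of the identity whenever the source is $FX'$. This shows that $F$ is full.

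If $v\colon X\to X'$ is nonzero, with $X$ indecomposable, the connecting map $X\to SX$ of the AR triangle factors through $v$. This connecting map is not killed by $F$, because AR triangles do not split. So $F$ is faithful.

The essential image $\T'$ of $F$ is stable under $S^{\pm1}$, and $\Hom(\T',Y)=0$ for every indecomposable $Y\notin\T'$. By Serre duality, $\Hom(Y,\T')=0$ as well. Hence $\T'$ is a direct factor.
\end{proof}

\begin{thm}\label{thm:ade}
Let $\T$ be a smooth and proper category over an algebraically closed field $\K$ of characteristic zero. Then $\usd\T<1$ if and only if $\T\cong\der(\md\K Q)$, where $Q$ is a finite disjoint union of Dynkin quivers of types $A$, $D$, $E$.
\end{thm}
\begin{proof}
For such a quiver, Example \ref{es:dim} gives $\usd\T=1-2/h$, where $h$ is the largest Coxeter number of a connected component.

Conversely, assume $\usd\T<1$. If the AR quiver had a component $\Z A_\infty$, Proposition \ref{prop:ainfty} and Theorem \ref{thm:mono} would give $(n-1)/(n+1)\le\usd\T$ for every $n$, which is impossible. By Lemmas \ref{lem:shape} and \ref{lem:block}, every indecomposable lies in a direct factor of Dynkin type. There are finitely many such factors, since $\T$ has a generator.
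\end{proof}

\begin{cor}
Let $\T$ be as in Theorem \ref{thm:ade}.
\begin{enumerate}
\item Either $\usd\T\ge1$, or $\usd\T=1-2/h$ for an integer $h\ge2$.
\item $\usd\T=0$ if and only if $\T$ is a finite product of copies of $\Perf(\K)$.
\item If $\usd\T<1$, then $\T$ has a full strong exceptional sequence and a heart of homological dimension at most $1$. In particular, a category with $K_0(\T)\otimes\Q=0$ has upper Serre dimension at least $1$.
\item A finite-dimensional algebra of finite global dimension which is fractional Calabi--Yau of dimension less than $1$ is derived equivalent to a product of path algebras of Dynkin quivers.
\end{enumerate}
\end{cor}
\begin{proof}
Items 1 and 2 follow from the formula $\usd\T=1-2/h$ in the previous proof, since $h=2$ only in type $A_1$. For item 3, take the indecomposable projectives and the heart $\md\K Q$. Item 4 is the theorem applied to the bounded derived category of the algebra.
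\end{proof}

\appendix
\section{Models over the sphere spectrum}

The Frobenius map requires pairs defined over a localization of $\Sph$. We construct them by adapting To\"en's spreading out argument \cite{toen} to ring spectra.

\begin{lem}\label{lem:spread}
Let the field $k$ be a filtered colimit of commutative ring spectra $k_i$. Every morphism of finite pairs over $k$, together with given presentations of the two algebras, is obtained by base change from such data over some $k_i$.
\end{lem}
\begin{proof}
The $\infty$-category of compact $k$-algebras is the colimit of the $\infty$-categories of compact $k_i$-algebras. Indeed, the comparison functor is fully faithful by compactness. Its image contains the free algebras on one generator, and it is closed under finite colimits. It is closed under retracts because filtered colimits preserve idempotent completeness \cite[Section 7.3.5]{lur}. For the same reasons, perfect modules and their morphisms descend along filtered colimits of ring spectra.

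A smooth and proper dg algebra $A$ over $k$ is a compact $k$-algebra \cite[Corollary 2.13]{tv}. So $A\simeq R\otimes_{k_i}k$ for a compact $k_i$-algebra $R$. The fibre of the multiplication $R\otimes_{k_i}R\to R$ corepresents derivations, that is, sections of trivial square-zero extensions of $R$. It is therefore a compact bimodule, and $R$ is smooth.

We next make $R$ proper, increasing $i$ whenever necessary. The complex $A$ descends to a perfect $k_i$-module $V$. By compactness of $R$, the action of $A$ on itself descends to an action of $R$ on $V$. Since $R$ is smooth, $V=V\otimes_RR$ lies in the thick subcategory generated by $V\otimes_{k_i}R$, so it is a perfect $R$-module. The perfect modules $R$ and $V$ become equivalent over $k$, hence over some $k_i$. Thus $R$ is perfect over $k_i$.

The morphism of algebras descends by compactness of its source. The two bimodules, the morphism between them and the presentations involve finitely many perfect bimodules, morphisms from perfect bimodules, and homotopies. So they descend as well.
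\end{proof}

\begin{prop}\label{prop:model}
Let $(B,N)\to(A,M)$ be a morphism of finite pairs over $\K$ which is nonzero on $\HH_0$. Fix presentations of $A$ and $B$, and an integer $n\ge1$. Then there are $m\ge1$ and a morphism $(\tilde B,\tilde N)\to(\tilde A,\tilde M)$ of finite pairs over $\Sph[1/m]$ such that:
\begin{enumerate}
\item $\tilde A$ and $\tilde B$ have presentations of the same lengths and widths as the given ones;
\item for $j\le n$ and $p\nmid m$, the complexes $\tilde M^j\otimes\F_p$ and $\tilde N^j\otimes\F_p$ have cohomology in the same degrees as $M^j$ and $N^j$, respectively;
\item the induced map on $\pi_0\THH\otimes\Q$ is nonzero.
\end{enumerate}
\end{prop}
\begin{proof}
We first reduce to $\K=\Q$. By Lemma \ref{lem:spread}, the data descend to a finitely generated $\Q$-subalgebra $O\subset\K$. Over $O$, the first $n$ powers of the bimodules and the two Hochschild complexes are perfect. After inverting a nonzero element of $O$, we may assume that their cohomology modules are free, and that so is the cokernel of the map on $\HH_0$. Base change to the residue field $L$ of a maximal ideal then preserves the degrees of the cohomology and the rank of this map.

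The field $L$ is a finite separable extension of $\Q$. For a dg $L$-algebra $A$, the bimodule $A\otimes_LA$ is thus a direct summand of $A\otimes_\Q A$. So restriction of scalars to $\Q$ preserves finite pairs, and the lengths and widths of presentations. It does not change tensor powers of bimodules and, by separability, it does not change their Hochschild homology.

Now let $\K=\Q$, which is the filtered colimit of the ring spectra $\Sph[1/m]$. Lemma \ref{lem:spread} gives a morphism of finite pairs satisfying items 1 and 3. The spectra $\tilde M^j$ and $\tilde N^j$ are perfect over $\Sph[1/m]$, so their total integral homology is finitely generated over $\Z[1/m]$. After replacing $m$ by a multiple, it is free for all $j\le n$. This gives item 2.
\end{proof}

\phantomsection
\end{document}
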